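\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\IDLA}{{\sf IDLA}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}

\title{Containing Competitive Erosion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Competitive erosion is a two-colour version of internal diffusion limited aggregation in which each colour grows at the expense of the other. Propp predicted that the interface between the colours is conformally invariant. We prove this for point sources in every bounded simply connected planar domain. The proof rests on an identity that holds on every finite graph, and it also yields Euclidean balls as limit shapes on supercritical percolation clusters.

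We then determine the width of the interface on the planar cylinder of size $n$. With high probability the largest deviation from the flat interface is of exact order $\log n$, and the mean square deviation is asymptotic to $\frac1{2\pi}\log n$. The upper bound on the largest deviation holds in all dimensions. The bound known previously was $o(n)$.
\end{abstract}

\section{Introduction}

Internal diffusion limited aggregation (\IDLA) grows a set by releasing random walks from a source and adding the first vertex that each walk finds outside the set \cite{DF}. \emph{Competitive erosion}, proposed by Propp, plays two such processes against each other. Every vertex of a finite graph is blue or red. A particle walks from the blue source until it meets a red vertex, and turns it blue. Then a particle from the red source does the opposite, and so on. The blue territory keeps its volume, and the question is where it settles.

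For \IDLA\ itself the picture is precise. On $\Z^d$ the aggregate is asymptotically a ball, by Lawler, Bramson and Griffeath \cite{LBG}. Its fluctuations are at most logarithmic, by Asselah and Gaudilli\`ere \cite{AG} and Jerison, Levine and Sheffield \cite{JLS}. For cylinders, see \cite{LS,BSY}. The shape also survives a perturbation of the graph. On supercritical percolation clusters, Shellef \cite{Shellef} proved the inner bound, and Duminil-Copin, Lucas, Yadin and Yehudayoff \cite{DLYY} deduced the outer bound without estimating harmonic measure. These proofs use that the aggregate only grows, and most of them use that the order of the particles is irrelevant.

Competitive erosion has neither property, and much less is known about it. Ganguly, Levine, Peres and Propp \cite{GLPP} treated the planar cylinder of size $n$ with sources on its two ends. They showed that at stationarity the colours are separated by a band of width $o(n)$, and they gave a heuristic which places the interface, on a general graph, along a level set of a Green function. In the plane this is Propp's prediction that the interface is conformally invariant. Ganguly and Peres \cite{GP} confirmed it for smooth domains and for sources spread over small discs, whose radius is sent to zero after the mesh. The model on $\Z$ with a common source is studied in \cite{GLS}.

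Our first result establishes the prediction for point sources, with no regularity assumption on the domain. Discretisations are defined in Section~\ref{s:assumptions}.

\begin{thm}\label{thm:propp}
Let $\Omega$ be a bounded simply connected planar domain, let $z_1\ne z_2$ be prime ends of $\Omega$, and let $0<\alpha<1$. Let $\Phi$ be the conformal map from $\Omega$ onto the strip $\R\times(0,1)$ that sends $z_1$ to $+\infty$ and $z_2$ to $-\infty$, translated so that $\Omega_\alpha=\{\re\Phi>0\}$ has area $\alpha\area(\Omega)$. Consider competitive erosion with point sources on a discretisation $(V_n,E_n)$ of $(\Omega,z_1,z_2)$ of mesh $1/n$, with $\lfloor\alpha|V_n|\rfloor$ blue vertices. At stationarity, the blue set $B$ satisfies
\[
n^{-2}\,\E\big|B\,\triangle\,(V_n\cap\Omega_\alpha)\big|\longrightarrow0 .
\]
\end{thm}

The limiting interface is thus a hyperbolic geodesic of $\Omega$. Theorem~\ref{thm:propp} follows from Theorem~\ref{thm:general} below, a quantitative form of the level set heuristic that holds on \emph{every} finite graph. The same theorem gives the analogue for competitive erosion of the shape theorem of \cite{Shellef,DLYY}, in the sense of volume. Our second main result, Theorem~\ref{thm:cyl}, replaces the width $o(n)$ of \cite{GLPP} by $O(\log n)$, and shows that this is the true order in the plane.

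Let us comment on the method. The Lyapunov function in \cite{GLPP,GP} is linear in the configuration, and its drift is hard to estimate. We use a quadratic one, the $H^{-1}$ norm, which is classical for Stefan problems \cite{Brezis}. Its drift can be computed exactly. For the logarithmic bound we borrow from \cite{JLS} the use of Poisson kernels as test functions and the iterative improvement of a rough bound. In \IDLA\ these test functions give martingales. Here they do not, and the main point is that the error is dominated by the drift of a second observable. As in \cite{DLYY}, a final containment step turns information about volumes into a bound on the farthest particle.

\subsection{Definition of competitive erosion}

Let $G=(V,E)$ be a finite connected graph, possibly with multiple edges. The blue and red \emph{sources} are probability measures $\mu_1,\mu_2$ on $V$. The state at time $t\in\{0,1,\dots\}$ is the set $B_t$ of blue vertices, of fixed size $m$ with $1\le m<|V|$. Run a simple random walk from $\mu_1$, and let $X_t$ be its first vertex outside $B_t$. Then run an independent walk from $\mu_2$, and let $Y_t$ be its first vertex in $B_t\cup\{X_t\}$. Set
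\[
B_{t+1/2}=B_t\cup\{X_t\},\qquad B_{t+1}=B_{t+1/2}\setminus\{Y_t\}.
\]
We write $\F_t$ for the history up to time $t$. \emph{At stationarity} means that $B_0$ has an arbitrary stationary law of the chain. We omit the time index when only one round is involved.

Let $Lf(z)=\sum_{z'\sim z}(f(z)-f(z'))$ and $\ip fh=\sum_{z\in V}f(z)h(z)$. Let $R(z,z')$ be the effective resistance, which is at most the graph distance. The \emph{potential} $g$ is a solution of
\[
Lg=\mu_1-\mu_2 .
\]
Let $B_*$ be a set of $m$ vertices on which $g$ takes its $m$ largest values. We add a constant to $g$ so that $g\ge0$ on $B_*$ and $g\le0$ elsewhere. Any such choice of $B_*$ and of the constant is allowed.

\subsection{Assumptions}\label{s:assumptions}

Theorem~\ref{thm:general} needs no assumption on $G$. The other results concern three families of graphs.

\medbreak\noindent\textbf{Planar domains $(D)$:} $\Omega_n$ is a Jordan domain made of squares of $n^{-1}\Z^2$, and $(V_n,E_n)$ consists of the vertices and edges of these squares. The sources are two boundary vertices $z_1^n,z_2^n$. We call this a \emph{discretisation} of $(\Omega,z_1,z_2)$ if $(\Omega_n,z_1^n,z_2^n)\to(\Omega,z_1,z_2)$ in the Carath\'eodory sense and $\area(\Omega_n)\to\area(\Omega)$.

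\medbreak\noindent\textbf{Percolation clusters $(P)$:} $\omega$ is the infinite cluster of supercritical bond percolation on $\Z^d$, $d\ge2$, conditioned to contain the origin $o$. Put $\omega_r=\{x\in\omega:|x|\le r\}$, with $|x|$ the Euclidean norm. The graph is obtained from $\omega$ by merging all vertices outside $\omega_{2n}$ into one vertex $\partial$ and deleting loops. The blue source is $o$, the red source is $\partial$, and $m=|\omega_n|$.

\medbreak\noindent\textbf{Cylinders $(C)$:} fix $d\ge2$ and $0<\kappa<1$. Let $\T=(\Z/n\Z)^{d-1}$ and $N=n^{d-1}$, and let $\ell_1,\ell_2$ be integers in $[\kappa n,n/\kappa]$. The graph is the nearest-neighbour graph on
\[
V=\{(x,y):\ x\in\T,\ y\in\Z+\tfrac12,\ -\ell_1<y<\ell_2\}.
\]
A \emph{level} is a set on which $y$ is constant. The blue source is uniform on the bottom level, the red source is uniform on the top level, and $N\ell_1\le m<N(\ell_1+1)$. With $\Lambda=\{y<0\}$, the \emph{width} of a configuration is
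\[
W(B)=\max\{|y(z)|:\ z\in B\triangle\Lambda\},\qquad W(\Lambda)=0 .
\]

\subsection{Main results}

The first theorem says that vertices of the wrong colour are confined to the region where the potential is small.

\begin{thm}\label{thm:general}
On every finite connected graph and for all sources, at stationarity,
\[
\E\sum_{z\in B\triangle B_*}|g(z)|\ \le\ \tfrac12\,\E R(X,Y)\ \le\ \tfrac12\max_{z,z'}R(z,z').
\]
\end{thm}

Its applications require only the asymptotics of $g$ and a bound on the diameter.

\begin{cor}\label{cor:perco}
In the setting $(P)$, for almost every $\omega$, at stationarity $\E|B\triangle\omega_n|=o(n^d)$.
\end{cor}

On cylinders we control every vertex.

\begin{thm}\label{thm:cyl}
Consider the setting $(C)$.
\begin{enumerate}
\item[(i)] There is a constant $C$, and for every $a>0$ a constant $C_a$, such that for large $n$, every initial state and every $t\ge Cn^d\log n$,
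\[
\Pr[W(B_t)>C_a\log n]\le n^{-a}.
\]
In particular this holds at stationarity.
\item[(ii)] At stationarity, let $\sigma^2=\frac2N\,\E\sum_{z\in B\triangle\Lambda}|y(z)|$. Then $\sigma^2=O(1)$ if $d\ge3$, and
\[
\sigma^2=\frac1{2\pi}\log n+O(\sqrt{\log n})\qquad\text{if }d=2 .
\]
\item[(iii)] If $d=2$, there is $c>0$ such that at stationarity $\Pr[W(B)\ge c\log n]\to1$.
\end{enumerate}
\end{thm}

If $B$ is the region below the graph of an integer-valued function $h$, then $2\sum_{B\triangle\Lambda}|y|=\sum_xh(x)^2$. So $\sigma^2$ is the mean square height of the interface. We do not know whether $\log n$ is the true order of the width for $d\ge3$. Logarithmic bounds on the width in the settings $(D)$ and $(P)$ are not proved here.

\section{Limit shapes in planar domains and on percolation clusters}

We first deduce the two shape theorems from Theorem~\ref{thm:general}.

\begin{proof}[Proof of Theorem~\ref{thm:propp}]
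Split the outer face into two parts, one along the counterclockwise boundary arc from $z_2^n$ to $z_1^n$ and one along the complementary arc. Define $g^*$ on faces to be $0$ on the first part, and to increase by $g(v)-g(u)$ when an edge from $u$ to $v$ is crossed from right to left. Since $Lg=\delta_{z_1^n}-\delta_{z_2^n}$, this is consistent and $g^*=1$ on the second part. The increments of $g$ around a square sum to zero, so $g^*$ is discrete harmonic on the inner faces. It is therefore the discrete harmonic measure of the second arc.

Under Carath\'eodory convergence, discrete harmonic measures of arcs and their discrete gradients converge locally uniformly to their continuous counterparts \cite[Theorem~3.12]{CS}. Here the limit is $\im\Phi$. Summing the relation between $g$ and $g^*$ along paths gives constants $c_n$ such that $g+c_n\to\re\Phi$ locally uniformly.

Given $\eps>0$, take a connected finite union of closed squares $Q\subset\Omega$ with $\area(\Omega\setminus Q)<\eps$. For large $n$, the domain $\Omega_n$ contains a neighbourhood of $Q$ and $|V_n\setminus Q|\le C\eps n^2$. A shortest path from any vertex to $Q$ has length at most $|V_n\setminus Q|$, and any two vertices of $Q$ are at distance $O(n)$. Hence the diameter of the graph is $o(n^2)$. Also $c_n\to0$, because $|B_*|/n^2\to\area(\Omega_\alpha)$ and $c\mapsto\area\{\re\Phi>c\}$ is continuous and strictly decreasing.

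Fix $\delta>0$. For large $n$, on $Q\cap\{|\re\Phi|\ge\delta\}$ the function $g$ has the sign of $\re\Phi$ and $|g|\ge\delta/2$. By Theorem~\ref{thm:general}, this region contains $o(n^2)$ vertices of $B\triangle(V_n\cap\Omega_\alpha)$ in expectation. The proportion of vertices outside the region is arbitrarily small for small $\eps$ and $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perco}]
We use two facts about almost every $\omega$. First, the graph distance from $o$ to $x$ is at most $C(\omega)|x|$, by \cite{AP}. So our graph has diameter $O(n)$. Second, by \cite[Theorem~2]{DG}, there is a function $\Gamma$ on $\omega$ with $L\Gamma=\delta_o$ and
\[
\Gamma(x)=\bar\Gamma(|x|)+o(|x|^{2-d})\qquad(|x|\to\infty),
\]
where $\bar\Gamma(r)=cr^{2-d}$ if $d\ge3$ and $\bar\Gamma(r)=-c\log r$ if $d=2$, with $c>0$.

The function $g-\Gamma$ is harmonic in $\omega_{2n}$. By the maximum principle it is constant there up to $o(n^{2-d})$. Since $\Gamma$ is superharmonic, its minimum over a ball is at least its minimum over the outer boundary of that ball. As $m=|\omega_n|$, we may therefore choose the normalisation of $g$ so that
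\[
g=\Gamma-\bar\Gamma(n)+o(n^{2-d})\ \text{ on }\omega_{2n},\qquad g(\partial)=\bar\Gamma(2n)-\bar\Gamma(n)+o(n^{2-d}).
\]
Thus $g\ge c_\eps n^{2-d}$ on $\omega_{(1-\eps)n}$ and $g\le-c_\eps n^{2-d}$ off $\omega_{(1+\eps)n}$, for large $n$. Theorem~\ref{thm:general} gives $\E|B\triangle\omega_n|\le C\eps n^d+O(n^{d-1}/c_\eps)$, and $\eps$ is arbitrary.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}

Let $u_1(z)$ be the expected number of visits of the blue walk to $z$ before it stops, given $B$, divided by the degree of $z$. Define $u_2$ in the same way for the red walk, given $B_{1/2}$. These functions are nonnegative, $u_1$ is supported on $B$, and $u_2$ is supported off $B_{1/2}$. Counting arrivals and departures at each vertex gives
\begin{equation}\label{eq:exit}
\Pr[X=\cdot\mid B]=\mu_1-Lu_1,\qquad\Pr[Y=\cdot\mid B_{1/2}]=\mu_2-Lu_2 .
\end{equation}
Put $\eta_t=\one_{B_t}-\one_{B_*}$. It has total sum zero, so $\mathcal E_t=\ip{\eta_t}{L^{-1}\eta_t}$ is well defined.

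\begin{lemma}\label{lem:energy}
For every initial state $B$,
\[
\E[\mathcal E_1-\mathcal E_0]=\E R(X,Y)-2\,\E\sum_{z\in B\triangle B_*}\big(|g|+u_1+u_2\big)(z).
\]
\end{lemma}

\begin{proof}
Write $\eta=\eta_0$ and let $L\psi=\eta$. Since $\eta_1=\eta+\delta_X-\delta_Y$,
\[
\mathcal E_1-\mathcal E_0=2\big(\psi(X)-\psi(Y)\big)+R(X,Y).
\]
By \eqref{eq:exit} and the symmetry of $L$,
\[
\E[\psi(X)-\psi(Y)]=\ip{Lg}{\psi}-\ip{u_1}{\eta}+\E\ip{u_2}{\eta}=\E\ip{g-u_1+u_2}{\eta}.
\]
On $B\setminus B_*$ we have $\eta=1$, $g\le0$ and $u_2=0$. On $B_*\setminus B$ we have $\eta=-1$, $g\ge0$ and $u_1=0$. Hence $(g-u_1+u_2)\eta=-(|g|+u_1+u_2)|\eta|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
At stationarity $\E\mathcal E_1=\E\mathcal E_0$. Apply Lemma~\ref{lem:energy} and use $u_1,u_2\ge0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cyl}}

From now on $G$ is the cylinder and $n$ is large. Constants depend only on $d$ and $\kappa$, unless they carry the subscript $a$. Let $e$ be the upward unit vector and put $\rho_t=\one_{B_t}-\one_\Lambda$. At all integer and half-integer times,
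\[
y\rho_t\ge0\qquad\text{and}\qquad\Big|\sum_z\rho_t(z)\Big|\le N .
\]
Exchanging the colours and reflecting $y$ turns $(B_{t+1/2})$ into a chain of the same kind, with $\ell_1$ and $\ell_2$ swapped. The proof of (i) uses nothing about $m$ beyond the last display, so each of its statements about blue particles has a red counterpart. A function $p$ on $\T$ is also viewed as a function on $V$ that does not depend on $y$, and $\bar p$ denotes its sum over $\T$.

\subsection{A single particle}

Let $S$ be the blue walk, continued for ever, and let $\tau$ be its exit time from $B$. Let $\tau_k$ be its first time at level $k$. For $z$ at level $k$, define
\[
J(z)=N\,\Pr[\tau_k\le\tau,\ S(\tau_k)=z\mid B].
\]
By translation invariance $S(\tau_k)$ is uniform on its level, and the walk arrives there from below. Hence
\begin{equation}\label{eq:J}
0\le J(z)\le\one_B(z-e),
\end{equation}
where the right side is read as $1$ on the bottom level. Let $b_k$ be the number of blue sites at level $k$. The first site of level $k$ visited by the unstopped red walk is also uniform, and if this site is blue then $y(Y)\ge k$. Therefore
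\begin{equation}\label{eq:tails}
\Pr[y(X)\ge k\mid B]\le\frac1N\sum_{y(z)=k}J(z)\le\frac{b_{k-1}}N,\qquad
\Pr[y(Y)\ge k\mid B]\ge\frac{b_k}N .
\end{equation}

The next lemma localises the first of these bounds. It says that the particle lands below the mean height of the interface, up to a lattice term, and that the discrepancy is described by one nonnegative function.

\begin{lemma}\label{lem:ladder}
Let $K\ge1$ with $K+3\le\min(\ell_1,\ell_2)$, and let $B$ be a fixed set with $W(B)\le K+1$. There is a function $D\ge0$, supported in $\{|y|\le K+2\}$, with the following property. If $Lf=0$ off the top level, then $f$ has the same sum $\bar f$ over each level, and
\[
N\,\E f(X)=\bar f,\qquad
N\,\E[y(X)f(X)]=\sum_z\rho(z)f(z+e)+\tfrac12\bar f-\ip Df .
\]
\end{lemma}

\begin{proof}
Summing $Lf=0$ over successive levels, from the bottom up, shows that the level sums agree. The walk does not reach the top level by time $\tau$, so $f(S(t\wedge\tau))$ is a martingale. This gives the first formula.

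Let $y^*$ be the highest level reached by time $\tau$. Optional stopping at $\tau_k$ gives
\[
N\,\E[f(X);\,y^*\ge k]=\sum_{y(z)=k}J(z)f(z).
\]
Since $y^*=-\frac12+\sum_k(\one_{\{y^*\ge k\}}-\one_{\{k<0\}})$, where $k$ runs over all levels,
\[
N\,\E[y^*f(X)]=\ip{J-\one_\Lambda}f-\tfrac12\bar f .
\]
Put $D'(z)=\one_B(z-e)-J(z)$, which is nonnegative by \eqref{eq:J}. Then $J-\one_\Lambda=\rho(\cdot-e)+\one_{\{y=1/2\}}-D'$. The second formula follows with
\[
D(z)=D'(z)+N\,\E[y^*-y(X);\,X=z].
\]
Both terms are nonnegative. Both vanish outside the stated strip, since all sites below the level $-K-1$ are blue and all sites above the level $K+1$ are red.
\end{proof}

\subsection{Test functions}

A function $h$ on $(\R/2\pi\Z)^{d-1}$ acts on functions on $\T$ as a Fourier multiplier. It is also the \emph{symbol} of the function $x\mapsto N^{-1}\sum_\theta h(\theta)e^{i\theta\cdot x}$, where $\theta$ runs over the $N$ frequencies of $\T$. We represent $\theta$ in $[-\pi,\pi]^{d-1}$. Define $\gamma=\gamma(\theta)\ge0$ by
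\[
\sinh^2(\gamma/2)=\sum_j\sin^2(\theta_j/2).
\]
The functions $e^{i\theta\cdot x\pm\gamma y}$ are then harmonic. Moreover $\gamma\asymp|\theta|$ and $|\partial^\beta\gamma|\le C|\theta|^{1-|\beta|}$ for $|\beta|\le d+1$.

For $i=1,2$, let $\nu_i=\tanh(\ell_i\gamma)$ when $n|\theta|\ge2$ and $\nu_i=1$ when $n|\theta|\le1$, with a smooth interpolation in between. Then $c\le\nu_i\le1$ and $|\partial^\beta\nu_i|\le C|\theta|^{-|\beta|}$. Define the multipliers
\[
A_i=\gamma\nu_i,\qquad A=A_1+A_2,\qquad U_i^y=\cosh(\gamma y)+\nu_i\sinh(\gamma y).
\]
At every frequency of $\T$ we have $U_1^y=\cosh(\gamma(y+\ell_1))/\cosh(\gamma\ell_1)$. So, for any $p$ on $\T$, the function $f(x,y)=U_1^yp(x)$ satisfies $Lf=0$ off the top level, and $\bar f=\bar p$. Its red counterpart is $U_2^{-y}p$.

All our estimates are in terms of the periodised Poisson kernel
\[
w_s(x)=\sum_{j\in\Z^{d-1}}\frac s{(s^2+|x+nj|^2)^{d/2}},\qquad s\ge1 .
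\]
It satisfies $\bar w_s\asymp1$, $w_s\le C(s^{1-d}+N^{-1})$ and $|\partial_sw_s|\le Cw_s/s$. By Poisson summation, its symbol is $\hat w_s(\theta)=c_d\sum_je^{-s|\theta+2\pi j|}$.

\begin{lemma}\label{lem:kernels}
There are constants $C_0,C_1$ with the following property. Let $K\ge1$, $s\ge C_0K$, $|y|\le K+2$ and $1\le r\le s$. Put $p=e^{-(s-r)A}w_r$ and $w=w_s$. Then, for $i=1,2$, pointwise on $\T$,
\begin{gather*}
|p|\le C_1w,\qquad|A_ip|\le C_1\frac ws,\qquad|A^2p|\le C_1\frac w{s^2},\qquad|U_i^yp-p|\le C_1\frac{Kw}s,\\
|U_i^yA_ip-A_ip|\le C_1\frac{Kw}{s^2},\qquad|p-U_i^yp+yU_i^yA_ip|\le C_1\frac{K^2w}{s^2}.
\end{gather*}
The choice $r=s$ gives these bounds for $p=w$.
\end{lemma}

\begin{proof}
Say that a continuous symbol $h$ has \emph{scale $s$} if, for $\theta\ne0$,
\[
|h|\le Ce^{-cs|\theta|},\qquad|\partial^\beta h|\le Cs|\theta|^{1-|\beta|}e^{-cs|\theta|}\quad(1\le|\beta|\le d+1).
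\]
The symbols $\hat w_s$ and $e^{-(s-r)A}\hat w_r$ have scale $s$.

We claim that a function whose symbol has scale $s$ is bounded by $Cw_s$. After subtracting a bounded multiple of $\hat w_s$, we may assume $h(0)=0$. The second estimate then holds also for $\beta=0$, with a smaller $c$. Decompose $h$ by a smooth dyadic partition of unity. Integrating by parts $d+1$ times, the piece supported on $|\theta|\asymp\lambda$ has Fourier coefficient at $x\in\Z^{d-1}$ at most
\[
Cs\lambda^de^{-cs\lambda}(1+\lambda|x|)^{-d-1}.
\]
The sum over dyadic $\lambda$ is at most $Cs(s+|x|)^{-d}$. Periodising modulo $n$ proves the claim.

The multipliers $U_i^y-1$ and $1-U_i^y+yU_i^yA_i$ are smooth functions of $(\gamma y,\nu_i)$ that vanish at $\gamma y=0$ to order $j=1$ and $j=2$ respectively. Their derivatives of order $\beta$ are thus at most $C(K|\theta|)^j|\theta|^{-|\beta|}e^{CK|\theta|}$. If $C_0$ is large, it follows that multiplication by any of
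\[
sA_i,\qquad\frac sK(U_i^y-1),\qquad\frac{s^2}{K^2}(1-U_i^y+yU_i^yA_i)
\]
preserves scale $s$, up to a change of constants. At most two such multiplications are needed for each bound, and the claim concludes the proof.
\end{proof}

\subsection{Local averages}

To first order, the interface evolves by $\partial_t\rho=-A\rho/N$. We test it against a solution of the backward equation, and add a term that absorbs the nonlinear error. Fix $K\ge1$ with $K+3\le\min(\ell_1,\ell_2)$, a radius $r\ge C_0K$, a time $T$, a sign $\pm$ and a point $x_0\in\T$. All kernels are now translated so as to be centred at $x_0$. For $0\le t\le T$ define
\[
s_t=r+\frac{T-t}N,\qquad p_t=e^{-(s_t-r)A}w_r,\qquad\varphi_t=\pm p_t+C_1\frac{y\,w_{s_t}}{s_t}.
\]
Note that $|\varphi_t|\le Cw_{s_t}$ on $\{|y|\le K+2\}$. Define martingale differences by
\[
\xi_t=\one_{\{W(B_t)\le K\}}\Big(\varphi_{t+1}(X_t)-\varphi_{t+1}(Y_t)-\E\big[\varphi_{t+1}(X_t)-\varphi_{t+1}(Y_t)\mid\F_t\big]\Big).
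\]

\begin{lemma}\label{lem:linear}
If $C_0$ is large enough, then on the event that $W(B_t)\le K$ for all integers $t<T$,
\begin{equation}\label{eq:linear}
\pm\ip{\rho_T}{w_r}\le\ip{\rho_0}{\varphi_0}+\sum_{t<T}\xi_t+C\Big(\log\frac{s_0}r+\frac{K^2}r+1\Big).
\end{equation}
Moreover, if $W(B_t)\le K$, then for every $s\ge C_0K$ and every centre,
\begin{equation}\label{eq:spread}
\E[w_s(X_t)\mid\F_t]\le C/N,\qquad\E[w_s(Y_t)\mid\F_{t+1/2}]\le C/N .
\end{equation}
Consequently $|\xi_t|\le C(s_t^{-1}+n^{-1})$ and $\E[\xi_t^2\mid\F_t]\le\frac CN(s_t^{-1}+n^{-1})$.
\end{lemma}

\begin{proof}
Condition on $\F_t$ and suppose $W(B_t)\le K$. Write $\rho=\rho_t$ and $\rho'=\rho_{t+1/2}=\rho+\delta_X$. Let $\E'$ be the expectation given $\F_{t+1/2}$. Let $D_1$ be the function given by Lemma~\ref{lem:ladder} for $B_t$, and $D_2$ its red counterpart for $B_{t+1/2}$.

Let $s\ge C_0K$ and $w=w_s$. By Lemma~\ref{lem:kernels}, $w/2\le U_i^yw\le2w$ for $|y|\le K+2$. Also $\ip{|\rho|}w\le CK$. Lemma~\ref{lem:ladder} with $f=U_1^yw$, and its red counterpart, therefore give \eqref{eq:spread} together with
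\begin{equation}\label{eq:Dbound}
\ip{D_1}w\le CK,\qquad\ip{D_2}w\le CK .
\end{equation}
The bounds on $\xi_t$ follow from \eqref{eq:spread} and $w_s\le C(s^{-1}+n^{-1})$.

Now take $s=s_{t+1}$ and $p=p_{t+1}$. On the strip $\{|y|\le K+2\}$, Lemma~\ref{lem:kernels} gives
\[
p=U_1^yp-yU_1^yA_1p+O(K^2w/s^2),\qquad yw=yU_1^yw+O(K^2w/s).
\]
Apply Lemma~\ref{lem:ladder} to $U_1^yp$, $U_1^yA_1p$ and $U_1^yw$, noting that $A_1p$ has sum zero. In the resulting sums against $\rho$ and $D_1$, remove the operators $U_1^y$ by Lemma~\ref{lem:kernels}. The errors are bounded by \eqref{eq:spread}, \eqref{eq:Dbound} and $\ip{|\rho|}w\le CK$. We obtain
\begin{align*}
N\,\E p(X)&=\bar p-\ip\rho{A_1p}+\ip{D_1}{A_1p}+O(K^2/s^2),\\
N\,\E[(yw)(X)]&=\ip\rho w+\tfrac12\bar w-\ip{D_1}w+O(K^2/s).
\end{align*}
The red counterparts, in which $y$ and $\rho$ change sign, are
\begin{align*}
N\,\E'p(Y)&=\bar p+\ip{\rho'}{A_2p}+\ip{D_2}{A_2p}+O(K^2/s^2),\\
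N\,\E'[(yw)(Y)]&=\ip{\rho'}w-\tfrac12\bar w+\ip{D_2}w+O(K^2/s).
\end{align*}
Combining the four identities, and using \eqref{eq:spread} to replace $\rho'$ by $\rho$, gives
\begin{align*}
N\,\E[\varphi_{t+1}(X)-\varphi_{t+1}(Y)]={}&\mp\ip\rho{Ap}+\ip{D_1}{\pm A_1p-C_1w/s}\\
&+\E\ip{D_2}{\mp A_2p-C_1w/s}+O\big(1/s+K^2/s^2\big).
\end{align*}
The two terms containing $D_1$ and $D_2$ are nonpositive, because $D_i\ge0$ and $|A_ip|\le C_1w/s$.

Since $p_t=e^{-A/N}p$, Taylor's formula and Lemma~\ref{lem:kernels} give $N(p-p_t)=Ap+O(w/s^2)$. Together with $|\partial_s(w_s/s)|\le Cw_s/s^2$ and $\ip{y\rho}w\le CK^2$, this yields
\[
N\ip\rho{\varphi_{t+1}-\varphi_t}=\pm\ip\rho{Ap}+O(K^2/s^2).
\]
The terms $\ip\rho{Ap}$ cancel, and we have shown that
\[
\ip{\rho_{t+1}}{\varphi_{t+1}}-\ip{\rho_t}{\varphi_t}\le\xi_t+\frac CN\Big(\frac1{s_{t+1}}+\frac{K^2}{s_{t+1}^2}\Big).
\]
Sum over $t<T$. Finally, $\ip{\rho_T}{\varphi_T}\ge\pm\ip{\rho_T}{w_r}$ because $y\rho_T\ge0$.
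\end{proof}

\subsection{Containment}

Let $1\le K\le n/\kappa$. Say that $B$ is \emph{$K$-porous} if, for every $x_0\in\T$, some level $j\in[-K,K/2]$ contains at least $c_2K^{d-1}$ red sites within horizontal distance $C_2K$ of $x_0$. The constants $c_2,C_2$ are fixed in the next lemma, which shows that the bound on local averages forces porosity.

\begin{lemma}\label{lem:porous}
There are constants $c_2,C_2$ and a time $T\le Cn^d$ with the following property. For every $a>0$, if $C_a\log n\le K\le n/\kappa$ and $3K/4\le\ell_2$, then from every initial state
\[
\Pr\big[W(B_t)\le K\text{ for all integers }t\le T,\ B_T\text{ is not $K$-porous}\big]\le n^{-a}.
\]
\end{lemma}

\begin{proof}
Suppose $W(B_T)\le K$, and let $q(x)$ be the number of red sites of $B_T$ in column $x$ below the level $K/2$. These sites lie in at most $2K$ levels of $[-K,K/2]$, and
\begin{equation}\label{eq:column}
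q(x)\ge\frac K2-1-\sum_y\rho_T(x,y).
\end{equation}
If $K>\kappa n/2$, sum \eqref{eq:column} over $x$. Since $|\sum\rho_T|\le N$, some level $j\in[-K,K/2]$ has at least $cN$ red sites. So $B_T$ is porous for suitable $c_2,C_2$.

Let now $K\le\kappa n/2$. Apply Lemma~\ref{lem:linear} with the sign $+$, $r=MK$ and $T=\lceil M'nN\rceil$, where $M$ and $M'$ are large constants. Summing the nonzero frequencies of $p_0$ gives $|p_0-\bar p_0/N|\le Ce^{-cM'}/N$. As $|\sum\rho_0|\le N$ and $s_0\ge r$, on the event $W(B_0)\le K$ we get
\[
\ip{\rho_0}{\varphi_0}\le C+CKe^{-cM'}+CK/M .
\]
Fix $M,M'$ so that the last two terms, together with the term $CK^2/r$ in \eqref{eq:linear}, add up to at most $K\bar w_r/8$.

The $\xi_t$ are bounded by a constant, and their conditional variances sum to at most $C\log n$. Freedman's inequality \cite{Freedman} states that a martingale with increments at most $b$ and total conditional variance at most $v$ exceeds $u$ with probability at most $\exp(-u^2/(2v+2bu))$. Hence, with probability at least $1-n^{-a}$, we have $\sum_t\xi_t\le C_a'\log n$ for all centres $x_0$. If $C_a$ is large and $W(B_t)\le K$ for all $t\le T$, then \eqref{eq:linear} gives
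\[
\ip{\rho_T}{w_r}\le K\bar w_r/4\qquad\text{for every centre }x_0 .
\]
By \eqref{eq:column}, $\sum_xq(x)w_r(x)\ge K\bar w_r/5$. So the red sites of some level $j\in[-K,K/2]$ carry $w_r$-mass at least $\bar w_r/10$. Choose $C_2$ so that the mass of $w_r$ beyond distance $C_2K$ from $x_0$ is at most $\bar w_r/20$. Since $w_r\le CK^{1-d}$, the required number of red sites lies within that distance.
\end{proof}

Porosity makes the first inequality for $J$ strict by a fixed factor. The highest blue sites are then removed faster than they are created.

\begin{lemma}\label{lem:contract}
There is a time $T_1\le Cn^d$ such that, for every $a>0$ and $C_a\log n\le K\le n/\kappa$, from every initial state
\[
\Pr\big[W(B_t)\le K\text{ for all integers }t\le T_1,\ B_{T_1}\text{ has a site above }0.9K-1\big]\le n^{-a}.
\]
\end{lemma}

\begin{proof}
We may assume $3K/4\le\ell_2$, as otherwise there is no such site. We first show that if $B$ is $K$-porous and $W(B)\le K$, then
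\begin{equation}\label{eq:loss}
J(z)\le(1-c_3)\one_B(z-e)\qquad\text{whenever }y(z)\ge3K/4,
\end{equation}
for a constant $c_3>0$. By \eqref{eq:J} it is enough to prove $J(z)\le1-c_3$ for $z=(x_0,k)$ with $3K/4\le k\le K+1$.

Let $j$ be the level that porosity provides for $x_0$, and let $f(v)=\Pr_v[S(\tau_k)=z]$. If $S(\tau_j)$ is red then $\tau<\tau_k$. Since $S(\tau_j)$ is uniform on its level,
\[
1-J(z)\ge\sum_{x:\ (x,j)\text{ red}}f(x,j).
\]
With probability at least $\frac12$, a walk from level $j$ reaches level $k$ within $CK^2$ steps and with horizontal displacement at most $C'K$. By translation invariance, $\sum_{|x-x_0|\le C'K}f(x,j)\ge\frac12$. After reflection across the bottom and lifting to $\Z^d$, the function $f$ is positive and harmonic within distance $K/5$ of level $j$. The Harnack inequality \cite[Section~6.3]{LL}, along a bounded chain of balls, gives $f(x,j)\ge cK^{1-d}$ for $|x-x_0|\le C_2K$. This proves \eqref{eq:loss}.

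Let $k_0$ be the least half-integer with $k_0\ge3K/4$. Fix $\lambda\in(0,\frac12)$ with $(1-c_3)e^\lambda\le1-c_3/2$, and put
\[
\chi(k)=(e^{\lambda(k-k_0)}-1)_+,\qquad\chi'_k=\chi(k)-\chi(k-1),\qquad Z_t=\sum_{z\in B_t}\chi(y(z)).
\]
For $k>k_0$ we have $\chi'_{k+1}=e^\lambda\chi'_k$ and $\chi'_k\ge(1-e^{-\lambda})\chi(k)$. Also $\chi'_{k_0+1}\le1$. If $B_t$ is $K$-porous and $W(B_t)\le K$, then \eqref{eq:tails} and \eqref{eq:loss} give
\[
\E[Z_{t+1}-Z_t\mid\F_t]\le\frac1N\sum_{k>k_0}\chi'_k\big((1-c_3)b_{k-1}-b_k\big)
\le1-\frac{c_3}{2N}\sum_{k>k_0}\chi'_kb_k\le1-\frac cNZ_t .
\]

Let $T$ be the time in Lemma~\ref{lem:porous}. Let $\mathcal A$ be the event that $B_t$ is $K$-porous and $W(B_t)\le K$ for all integers $t\in[T,T_1)$. We have $Z_T\le e^{Cn}$ deterministically. If $T_1=T+\lceil C'nN\rceil$ with $C'$ large, iterating the last display gives $\E[Z_{T_1};\mathcal A]\le CN$. A blue site above $0.9K-1$ forces $Z_{T_1}\ge e^{\lambda K/10}$. By Markov's inequality, this event and $\mathcal A$ occur together with probability at most $n^{-a}/2$, if $C_a$ is large. Finally, apply Lemma~\ref{lem:porous}, with exponent $a+d+1$, to each time interval $[t-T,t]$. It shows that the probability that $W(B_t)\le K$ up to time $T_1$ while $\mathcal A$ fails is at most $n^{-a}/2$.
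\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}(i)]
Put $a'=a+d+2$ and $K_i=0.9^i\,n/\kappa$. Let $I=O(\log n)$ be the first index with $K_I<C_{a'}\log n$, where $C_{a'}$ is given by Lemma~\ref{lem:contract}. Fix $t\ge I(T_1+1)$. Let $\mathcal W_i$ be the event that $W\le K_i$ at all integer and half-integer times in
\[
\big[t-(I-i)(T_1+1),\ t\big].
\]
The event $\mathcal W_0$ always holds. On $\mathcal W_i\setminus\mathcal W_{i+1}$, at some time $t'$ in the shorter interval there is a blue site above $K_{i+1}$ or a red site below $-K_{i+1}$. In the first case $B_{\lfloor t'\rfloor}$ has a site above $K_{i+1}-1$, because a new blue site is adjacent to an old one or lies on the bottom level. Moreover $W\le K_i$ during the preceding $T_1$ rounds. For each $t'$, Lemma~\ref{lem:contract} bounds the probability of this by $n^{-a'}$. The second case is its red counterpart. A union bound over $i$ and $t'$ gives $\Pr[\mathcal W_I]\ge1-n^{-a}$.
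\end{proof}

\subsection{The mean square height}

We use standard resistance estimates; see \cite[Chapter~2]{LP} and, for the planar potential kernel, \cite[Theorem~4.4.4]{LL}. On the cylinder, $\max R\le C$ if $d\ge3$ and $\max R\le C\log n$ if $d=2$. For $d=2$ and $z,z'$ in $\{|y|\le\kappa n/2\}$,
\begin{equation}\label{eq:resistance}
R(z,z')=\frac1\pi\log(1+|z-z'|)+O(1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}(ii)]
Take $B_*$ to be $\Lambda$ together with a part of the level $\frac12$, and $g=(\frac12-y)/N$. Each level has $N$ sites, so
\begin{equation}\label{eq:volume}
\E|B\triangle\Lambda|/N\le C(1+\sigma),\qquad\E\sum_{B\triangle B_*}|g|=\tfrac12\sigma^2+O(1+\sigma).
\end{equation}
Theorem~\ref{thm:general} now gives $\sigma^2=O(1)$ for $d\ge3$ and $\sigma^2=O(\log n)$ for $d=2$.

Let $d=2$. By stationarity, $y(X)$ and $y(Y)$ have the same law. If $H$ has this law, then \eqref{eq:tails} gives
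\[
\E b_k/N\le\Pr[H\ge k]\le\E b_{k-1}/N .
\]
Summing by parts and using \eqref{eq:volume}, we obtain $\E H^2=\sigma^2+O(1+\sigma)$.

Suppose that $B$ avoids the top level, and let $j>0$. Testing \eqref{eq:exit} against $(y-j)_+$ gives
\[
\sum_{y(z)=j}u_1(z)=\E[(y(X)-j)_+\mid B].
\]
The sum of $u_1$ over $B\triangle B_*$ lies between its sums over $\{y>\frac12\}$ and $\{y\ge\frac12\}$. By (i), $B$ meets the top level with probability smaller than any power of $n$, while $u_1$ is always polynomially bounded. Hence
\[
\E\sum_{B\triangle B_*}u_1=\tfrac12\E H_+^2+O(1+\sigma).
\]
The same argument gives $\frac12\E H_-^2+O(1+\sigma)$ for $u_2$. Lemma~\ref{lem:energy} at stationarity therefore reads
\[
\sigma^2=\tfrac12\E R(X,Y)+O(1+\sigma).
\]
By (i), and by \eqref{eq:spread} with $s=n/\log n$ and centre in the column of $X$, we have $\Pr[|X-Y|\le n/\log n]\le C/\log n$. With \eqref{eq:resistance} this gives $\E R(X,Y)=\frac1\pi\log n+O(\log\log n)$, and the result follows.
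\end{proof}

\subsection{The lower bound}

We apply Lemma~\ref{lem:linear} over scales up to $n^\delta$. The drift in \eqref{eq:linear} is then of order $\delta\log n$. We show that, at a well-chosen centre, the martingale exceeds any fixed multiple of this, provided $\delta$ is small.

\begin{proof}[Proof of Theorem~\ref{thm:cyl}(iii)]
Here $N=n$ and the chain is stationary. Let $0<\delta<\frac14$ and $\lambda\ge1$ be constants to be chosen. No constant $c,C$ below depends on them. Take $T=\lceil n^{1+\delta}\rceil$. By (i) we can choose $K=O(\log n)$ such that, with probability tending to one, $W(B_t)\le K$ for all $t\le T$. Use Lemma~\ref{lem:linear} with the sign $-$ and $r=K^2$. Write $\xi_t(x)$ for the martingale differences with centre $x$, and $\mathcal M(x)=-\sum_{t<T}\xi_t(x)$. Let $\mathcal G$ be the set of centres $x$ for which $\ip{|\rho_0|}{w_{s_0}}\le(\log n)^{3/4}$. It depends only on $B_0$. By \eqref{eq:volume} and Markov's inequality, $|\mathcal G|\ge n/2$ with probability tending to one. With probability tending to one, \eqref{eq:linear} gives, for all centres $x\in\mathcal G$,
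\begin{equation}\label{eq:lower}
\ip{\rho_T}{w_r}\ge\mathcal M(x)-C\delta\log n-C(\log n)^{3/4}.
\end{equation}

\emph{Variances.} Suppose $W(B_t)\le K$, and write $s=s_{t+1}$ and $\varphi=\varphi_{t+1}$. By Lemmas~\ref{lem:ladder} and~\ref{lem:kernels},
\[
n\,\E[\varphi(Y_t)\mid\F_{t+1/2}]=-\bar w_r+O(K/s)\le-c .
\]
For $Q\ge1$ we have $\min(w_s,Q^{-2}s^{-1})\le Cw_{Qs}/Q$, as one sees by treating the distances below and above $Qs$ separately. So, on the strip $\{|y|\le K+2\}$,
\[
|\varphi|\le Q^2s\,\varphi^2+Cw_{Qs}/Q .
\]
Take $Q$ to be a large constant and use \eqref{eq:spread}. This gives $\E[\varphi(Y_t)^2\mid\F_{t+1/2}]\ge c/(ns)$. The squared conditional mean is $O(n^{-2})$, so
\begin{equation}\label{eq:var}
\frac c{ns}\le\E[\xi_t(x)^2\mid\F_t]\le\frac C{ns}.
\end{equation}
If $|x-x'|\ge\sqrt n$, then at each point one of the two kernels $w_s$, centred at $x$ and at $x'$, is at most $Cs/n$. By \eqref{eq:spread},
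\begin{equation}\label{eq:cov}
\E\big[|\xi_t(x)\xi_t(x')|\mid\F_t\big]\le Cs/n^2,\qquad\E\big[|\xi_t(x)|\mid\F_t\big]\le C/n .
\end{equation}
The upper bounds in \eqref{eq:var} and \eqref{eq:cov} hold trivially when $W(B_t)>K$.

\emph{Second moment.} Define
\[
\mathcal Z_\lambda(x)=\prod_{t<T}\frac{e^{-\lambda\xi_t(x)}}{\E[e^{-\lambda\xi_t(x)}\mid\F_t]},
\]
which has mean one given $B_0$. Each denominator is at least one, and $|\xi_t|\le C/r\to0$. The product of the $t$-th factors at $x$ and $x'$ therefore has conditional mean at most
\[
1+4\lambda^2\Big(\E\big[|\xi_t(x)\xi_t(x')|\mid\F_t\big]+\E\big[|\xi_t(x)|\mid\F_t\big]\,\E\big[|\xi_t(x')|\mid\F_t\big]\Big).
\]
By \eqref{eq:cov}, $\E[\mathcal Z_\lambda(x)\mathcal Z_\lambda(x')\mid B_0]\le1+o(1)$ when $|x-x'|\ge\sqrt n$. By \eqref{eq:var}, it is at most $n^{C\lambda^2\delta}$ for all pairs. Suppose $C\lambda^2\delta\le\frac14$. If $|\mathcal G|\ge n/2$, the averages of $\mathcal Z_\lambda$ and of $\mathcal Z_{\lambda/2}$ over $\mathcal G$ then have conditional variance $o(1)$. So, with probability tending to one, some $x\in\mathcal G$ satisfies $\mathcal Z_\lambda(x)\ge\mathcal Z_{\lambda/2}(x)/2$.

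Put $v(x)=\sum_{t<T}\E[\xi_t(x)^2\mid\F_t]$. Expanding the logarithms of the denominators,
\[
\log\frac{\mathcal Z_\lambda(x)}{\mathcal Z_{\lambda/2}(x)}=\frac\lambda2\mathcal M(x)-\Big(\frac38+o(1)\Big)\lambda^2v(x).
\]
If $W(B_t)\le K$ for all $t\le T$, then $v(x)\ge c\delta\log n$ by \eqref{eq:var}. Hence, with probability tending to one, $\mathcal M(x)\ge c\lambda\delta\log n$ for some $x\in\mathcal G$.

Choose $\lambda$ so that $c\lambda$ exceeds the constant in \eqref{eq:lower} by $2$, and then $\delta$ so that $C\lambda^2\delta\le\frac14$. With probability tending to one, $\ip{\rho_T}{w_r}\ge\delta\log n$ for some centre. Since $\ip{\rho_T}{w_r}\le(W(B_T)+1)\bar w_r$ and $B_T$ has the stationary law, the proof is complete.
\end{proof}

\end{document}
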